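\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{mythm}{Theorem}

\def\lra{\longrightarrow}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cW{\mathcal W}
\def\fa{\mathfrak a}
\def\fP{\mathfrak P}
\def\dbar{\bar\partial}
\def\ve{\varepsilon}

\begin{document}

\title{Density of Rigid Elliptic Curves\\ on Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that rigid elliptic curves are Zariski dense on every quintic threefold
in a nonempty Zariski open set, and thus on most quintics defined over~$\Q$.
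They remain dense if their $j$-invariants are confined to any nonempty open subset of~$\C$.
This follows from a criterion for arbitrary projective Calabi-Yau threefolds,
which involves a finite-order neighborhood of one elliptic curve and
one rational curve meeting it.
The new curves bifurcate from large unramified covers of the elliptic curve,
after the rational curve has been flopped on one or two of the sheets.
The threefold stays fixed throughout the construction.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\subsection{Elliptic Curves on a Quintic Threefold}

The genus~$1$ Gromov-Witten invariants $N_{1,d}$ of a smooth quintic threefold
$X\subset\P^4$ are meant to count its elliptic curves of degree~$d$.
Their generating function was predicted in~\cite{BCOV} and computed by Zinger~\cite{Z}.
However, these numbers include contributions from multiple covers,
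reducible curves, and families.
They do not say which irreducible elliptic curves lie on a given quintic.
Many are expected: by a conjecture of Lang~\cite{La}, rational curves and images of
abelian varieties should be Zariski dense in every projective variety which is
not of general type.

The standard constructions of such curves use degenerations of~$X$.
Clemens~\cite{Cl} and Katz~\cite{Ka} obtained rigid rational curves in this way.
Kley~\cite{Kl} and Knutsen~\cite{Kn} obtained smooth isolated elliptic curves of
every degree $d\ge3$; see~\cite{Ra} for higher dimensions.
Each degree comes with its own Zariski open set of quintics.
Curves of unbounded degree are therefore obtained outside of countably many
hypersurfaces in the space of quintics, and these hypersurfaces could a priori contain
every quintic defined over a number field.
A general quintic also carries a one-parameter family of five-nodal plane sections
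(cf.~\cite{Va}), but they sweep out only a surface.

By an \textsf{elliptic curve} in $X$ we mean an irreducible curve of geometric genus~$1$.
Its $j$-invariant is that of its normalization.
We call it \textsf{rigid} if the map from the normalization to $X$ is an immersion
whose normal bundle has no nonzero sections.
A rigid elliptic curve of degree $d$ contributes exactly $1$ to~$N_{1,d}$.

\begin{mythm}
\label{quintic_thm}
There is a nonempty Zariski open set of smooth quintics $X\subset\P^4$
with the following property.
For every nonempty open subset $U\subset\C$ in the Euclidean topology,
the rigid elliptic curves in $X$ with $j$-invariant in $U$ are Zariski dense in~$X$.
\end{mythm}

In particular, Lang's conjecture holds for these quintics,
and the $j$-invariants of their rigid elliptic curves are dense in~$\C$.
We obtain Theorem~\ref{quintic_thm} from Theorem~\ref{main_thm}
of Subsection~\ref{crit_subs}.

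This falls short of an enumerative interpretation of the numbers~$N_{1,d}$.
We do not prove Clemens's finiteness conjecture.
Nor do we decide whether a general quintic is covered by elliptic curves,
which would contradict that conjecture by~\cite{Vo}.
We also do not know whether Theorem~\ref{quintic_thm} holds for every smooth quintic.

\subsection{Constructing Curves from Multiple Covers}

Let $E$ be a smooth elliptic curve in a Calabi-Yau threefold $X$ with normal bundle
$A\oplus A^{-1}$, where $\deg A=0$.
Arnold~\cite{Ar} observed that the neighborhood of an elliptic curve resembles
the neighborhood of a periodic orbit, and that resonances may
materialize as nearby compact curves.
They need not do so in a projective manifold; see~\cite{FT}.
The obstructions to linearizing such neighborhoods were introduced by Ueda~\cite{U}
and, in higher codimension, by Koike~\cite{Ko}.
In our setting the first obstruction plays the role of the twist
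in the theorem of Birkhoff and Lewis~\cite{BL} on periodic orbits.
Bifurcations of tori from their unramified covers, as the almost complex structure
varies, were analyzed by Taubes~\cite{Ta}.
Here it is the cover that varies.

On a suitable large cover of $E$, the bundle $A$ is nearly trivial.
A nearby curve should then be close to a constant section $W=(u,v)$ of the normal bundle.
After rescaling, the equation for this section is to leading order
\begin{equation}\label{lead_e}
\big(\kappa(uv)^k-\beta\big)HW=0,
\qquad\hbox{where}\quad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
The constant $\kappa$ is the twist, while $\beta$ measures the distance
from the pullback of $A$ to the trivial bundle.
The nonzero solutions of~\eqref{lead_e} form noncompact curves, and
the higher-order terms could destroy all of them.

We remove this degeneracy by using a rational curve $R$ that meets~$E$.
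Attaching rational curves in order to modify a normal bundle is a familiar device~\cite{GHS}.
We do so by flopping $R$ on one or two sheets of the cover, which avoids any gluing.
The effect on~\eqref{lead_e} is to add a linear term $MW$.
The new equation has nondegenerate nonzero solutions, and these persist.

The twist and the matrix $M$ are described in Section~\ref{nbhd_sec}.
In Section~\ref{anal_sec}, we solve the full equation and prove Theorem~\ref{main_thm}.
In Section~\ref{alg_sec}, we verify its assumptions for a plane cubic and
the residual conic on a general quintic.
The covers are chosen in Appendix~\ref{lattice_app}.

\subsection{A Density Criterion for Calabi-Yau Threefolds}
\label{crit_subs}

Let $X$ be a smooth complex projective threefold with trivial canonical bundle.
Suppose $E\subset X$ is a smooth elliptic curve with ideal sheaf $\cI$ and normal bundle
$$N=A\oplus A^{-1}, \qquad \deg A=0.$$
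The two projections of $N$ are sections
$$u\in H^0\big(A\otimes\cI/\cI^2\big) \qquad\hbox{and}\qquad
v\in H^0\big(A^{-1}\otimes\cI/\cI^2\big).$$
The monodromy of a holomorphic connection $\nabla$ on $A$ determines
a flat extension $A_{\nabla}$ of $A$ to a tubular neighborhood of~$E$.
We denote by $\nabla_0$ the unique such connection with unitary monodromy.

\begin{dfn}
\label{twist_dfn}
The pair $(E,\nabla)$ is \textsf{linear to order} $r$ if $u$ and $v$ extend to sections of
$A_{\nabla}\otimes\cI/\cI^{r+1}$ and $A_{\nabla}^{-1}\otimes\cI/\cI^{r+1}$, respectively.
The curve $E$ is \textsf{twisted} if there exists $k_0\ge1$ such that
$A^i\not\cong\O_E$ for $1\le i\le 2k_0+2$ and
$(E,\nabla_0)$ is not linear to order $2k_0+1$.
\end{dfn}

If $A$ is not torsion, $E$ is twisted if and only if $(E,X)$ is of finite type
in the sense of~\cite{Ko}.

\begin{mythm}
\label{main_thm}
Let $X$ be a smooth projective threefold with trivial canonical bundle and
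$E\subset X$ a twisted elliptic curve.
Suppose a smooth rational curve $R\subset X$ with normal bundle $\O(-1)^{\oplus2}$
passes through a point $y\in E$, and the image of $T_yR$ in $N_y$
lies in neither $A_y$ nor~$A_y^{-1}$.
Then for every nonempty open subset $U\subset\C$ there is a sequence of
rigid elliptic curves $C_n\subset X$ with $j(C_n)\in U$
such that each proper subvariety of $X$ contains $C_n$ for only finitely many~$n$.
\end{mythm}

The theorem imposes no Diophantine condition on $A$ and allows $A$ to be torsion.
This is essential for obtaining a Zariski open set in Theorem~\ref{quintic_thm}.
Since $\nabla_0$ does not depend algebraically on~$A$,
in Section~\ref{alg_sec} we exclude linearity for all connections at once.

\section{Neighborhoods of Elliptic Curves and Flops}
\label{nbhd_sec}

\subsection{Definitions and Notation}

Throughout Sections~\ref{nbhd_sec} and~\ref{anal_sec},
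the data $(X,E,R,y)$ are as in Theorem~\ref{main_thm}.
We write $E=\C/\Lambda$, with $y$ corresponding to $z=0$,
and abbreviate $\partial/\partial z$ and $\partial/\partial\bar z$ as $\partial$ and~$\dbar$.
Let $\chi\!:\Lambda\lra S^1$ be the character such that the sections of $A$
are the functions satisfying $u(z+\lambda)=\chi(\lambda)u(z)$.
Thus, $N$ is the quotient of $\C\times\C^2$ by the action
\begin{equation}\label{action_e}
\lambda\cdot(z,w)=\big(z+\lambda,D_{\lambda}w\big), \qquad
D_{\lambda}=\textnormal{diag}\big(\chi(\lambda),\chi(\lambda)^{-1}\big), \qquad w=(u,v).
\end{equation}
The components of other elements of $\C^2$ are indicated by the superscripts $u$ and~$v$.
We denote by $B\subset\C^2$ a ball around the origin, which is shrunk whenever necessary.

A smooth map $\Phi(z,w)$ from the product of a subset of $\C$ with $B$
to a complex threefold will be called \textsf{adapted} if it is a local diffeomorphism,
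is holomorphic in~$w$, and $\Phi(z,0)$ is holomorphic in~$z$.
For the complex structure pulled back by such a map,
$\partial_{\bar u}$ and $\partial_{\bar v}$ are of type $(0,1)$,
and so is $\dbar$ along $w=0$.
The bundle $T^{0,1}$ is therefore spanned by $\partial_{\bar u}$, $\partial_{\bar v}$, and
a unique vector field
$$Z=\dbar+\mu\,\partial+V^u\partial_u+V^v\partial_v,
\qquad\hbox{with}\quad \mu(z,0)=0,~~V(z,0)=0.$$
The brackets $[\partial_{\bar u},Z]$ and $[\partial_{\bar v},Z]$ lie both in $T^{0,1}$
and in the span of $\partial,\partial_u,\partial_v$, and so vanish.
Thus, $\mu$ and $V$ are holomorphic in~$w$.

The graph of a function $w(z)$ is a holomorphic curve if and only if
the lift of $\dbar+\mu\partial$ to the graph is of type $(0,1)$, i.e.
\begin{equation}\label{CR_e}
\dbar w+\mu(z,w)\,\partial w=V(z,w).
\end{equation}
The holomorphic sections of the normal bundle of this curve are the solutions
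of the linearization of~\eqref{CR_e}.

\subsection{A Normal Form}

\begin{lmm}
\label{normal_lmm}
There is a $\Lambda$-invariant adapted map $\Phi\!:\C\times B\lra X$ which
identifies $(\C\times B)/\Lambda$ with a neighborhood of $E$,
induces the identity on $E$ and on $N$, and satisfies
\begin{equation}\label{normal_e}
V(z,w)=\kappa(uv)^kHw+O\big(|w|^{2k+2}\big)
\qquad\hbox{for some}\quad k\ge1,~\kappa\in\C^*.
\end{equation}
\end{lmm}

{\it Proof:} Embed $X$ in a projective space with the Fubini-Study metric.
In the affine chart centered at $x\in E$, the orthogonal projection of $X$ to $T_xX$
is biholomorphic near~$x$, and its inverse depends smoothly on~$x$.
Composing these inverses with a smooth splitting $N\lra TX|_E$, we obtain a map $\Phi$
with all of the required properties, except possibly for~\eqref{normal_e}.
Since the constant functions are local holomorphic sections of~$N$, $V=O(|w|^2)$.

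Let $k_0$ be as in Definition~\ref{twist_dfn}.
Suppose $P(z,w)$ is smooth, equivariant with respect to~\eqref{action_e}, and
a homogeneous polynomial in $w$ of degree $i$, with $2\le i\le2k_0+1$.
Since
$$Z(w+P)=V+\dbar P+O\big(|w|^{i+1}\big),$$
taking $w+P$ as the new fiber coordinate adds $\dbar P$ to the degree~$i$ part of $V$
and preserves the parts of lower degree.
The coefficients of $u^av^b$ in $V^u$ and $V^v$ are sections of
$A^{1-a+b}$ and $A^{-1-a+b}$, respectively.
If $a+b=i$, these exponents do not exceed $2k_0+2$ in absolute value.
The operator $\dbar$ is surjective on the smooth sections of a nontrivial line bundle
of degree~$0$, while for the trivial bundle its image is complementary to the constants.
By induction on~$i$, we can thus arrange that
$$V=\sum_{i=1}^{k_0}(uv)^i\big(\kappa_iu,\kappa_i'v\big)+O\big(|w|^{2k_0+2}\big),
\qquad \kappa_i,\kappa_i'\in\C.$$

Suppose all $\kappa_i$ and $\kappa_i'$ vanish.
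The coordinates $u$ and $v$ are then smooth sections of $A_{\nabla_0}^{\pm1}$ whose
antiholomorphic differentials vanish to order $2k_0+2$ along~$E$.
Their Taylor polynomials of order $2k_0+1$, taken in holomorphic coordinates normal to~$E$,
are therefore holomorphic.
This makes $(E,\nabla_0)$ linear to order $2k_0+1$, contrary to the assumption.

Let $k$ be the smallest index with $(\kappa_k,\kappa_k')\neq0$.
It remains to show that $\kappa_k'=-\kappa_k$.
The holomorphic volume form of $X$ pulls back to
$$\rho\,\big(dz-\mu\,d\bar z\big)\wedge\big(du-V^ud\bar z\big)\wedge\big(dv-V^vd\bar z\big)$$
for a nowhere-zero $\Lambda$-invariant function~$\rho$.
Since this form is closed, $\rho$ is holomorphic in $w$ and
\begin{equation}\label{div_e}
\dbar\rho+\partial(\rho\mu)+\partial_u(\rho V^u)+\partial_v(\rho V^v)=0.
\end{equation}
Setting $w=0$, we find that $\rho(z,0)$ is a constant~$\rho_0$.
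Integrating the coefficient of $(uv)^k$ in~\eqref{div_e} over~$E$, we obtain
$\rho_0(k+1)(\kappa_k+\kappa_k')=0$, as needed.

\subsection{Flops on the Universal Cover}
\label{flop_subs}

A neighborhood of $R$ in $X$ is biholomorphic to a neighborhood of the zero section
in $\O(-1)^{\oplus2}$; see \cite{Lau} and~\cite{Re}.
Let $p$ be an affine coordinate on $R$ centered at $y$ and $(x,s)$ the fiber coordinates,
so that the other standard chart has coordinates $(1/p,px,ps)$.
Since $T_yE\neq T_yR$, after a linear change of $(x,s)$ we can assume that
$x$ is a coordinate on $E$ near $y$ and $s|_E=O(x^2)$.
The flop of $R$ has a chart with coordinates
\begin{equation}\label{flop_e}
(x,p^+,s^+)=(x,px,s/x).
\end{equation}
The inverse transformation $\psi$ is given in the two charts on $X$ by
$$(p,x,s)=(p^+/x,\,x,\,xs^+) \qquad\hbox{and}\qquad
(1/p,px,ps)=(x/p^+,\,p^+,\,p^+s^+).$$
Near the origin of $\C^3$, it is thus defined and locally biholomorphic outside of the line
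$$R^+=\{x=p^+=0\}.$$
It takes the points close to the origin to points close to~$R$.

Let $\Delta\subset\C$ be a small closed disk centered at~$0$.
The map $\Phi(z,0)$ lifts to a holomorphic embedding $\phi\!:\Delta\lra\C^3$
in the coordinates~\eqref{flop_e}, with
\begin{equation}\label{phi_e}
\phi(0)=0, \qquad (x\circ\phi)'\neq0, \qquad p^+\circ\phi=O(z^2).
\end{equation}

\begin{lmm}
\label{ext_lmm}
There is an adapted map $\Phi^+\!:\Delta\times B\lra\C^3$ such that
$\Phi^+(z,0)=\phi(z)$ and $\psi\circ\Phi^+=\Phi$ for all $z$ near the boundary of~$\Delta$.
\end{lmm}

{\it Proof:} For $z$ near the boundary, the expression for $\Phi$
in the coordinates~\eqref{flop_e} is
$$\phi(z)+L(z)w+Q(z,w), \qquad\hbox{with}\quad Q=O(|w|^2),~~\det(\phi',L)\neq0.$$
The Jacobian of $(x,p^+,s^+)$ with respect to $(x,p,s)$ is~$1$.
Thus, $\det(\phi',L)$ equals the corresponding determinant for $\Phi$
in the coordinates $(x,p,s)$.
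The latter is defined and nonzero on all of~$\Delta$,
and so the winding number of $\det(\phi',L)$ is zero.
Since the determinant induces an isomorphism on $\pi_1(\textnormal{GL}_2\C)$,
$L$ extends smoothly over $\Delta$ with $\det(\phi',L)\neq0$.
We extend $Q$ by multiplying it by a cutoff function of~$z$.

Given a subset $\Sigma\subset\Lambda$, we modify the complex structure on $\C\times B$
over each disk $\sigma+\Delta$ with $\sigma\in\Sigma$ by using
the translate of $\Phi^+$ under~\eqref{action_e} in place of~$\Phi$.
We call the result the \textsf{tube flopped at}~$\Sigma$.
The maps $\Phi$ and $\psi\circ\Phi^+$ combine into a map $\Psi$ from this tube to~$X$,
which is defined and locally biholomorphic outside of the preimages of~$R^+$.
Holomorphic graphs in the flopped tube are still described by~\eqref{CR_e},
with new coefficients $\mu$ and $V$ over $\Sigma+\Delta$.
These still vanish for $w=0$, but $V$ now has a linear part $V_1(z)w$,
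which is supported in $\Sigma+\Delta$.

Let $e\in\C^2$ be the image of $\partial_p$ in $N_y$ and put $e_{\sigma}=D_{\sigma}e$.
By the assumption of Theorem~\ref{main_thm}, $e^ue^v\neq0$.

\begin{prp}
\label{scat_prp}
There is a set $\Sigma\subset\Lambda$, with one or two elements, with the following properties.\\
(i) For every $W_0\in\C^2$, the equation $\dbar W=V_1W$ on $\C$
has a unique solution tending to $W_0$ at infinity.
Outside of $\Sigma+\Delta$, it equals
\begin{equation}\label{rat_e}
W_0+\sum_{\sigma\in\Sigma}\frac{t_{\sigma}e_{\sigma}}{z-\sigma}
\qquad\hbox{for some}\quad t_{\sigma}=t_{\sigma}(W_0)\in\C.
\end{equation}
(ii) The matrix $M$ defined by $MW_0=\sum_{\sigma}t_{\sigma}e_{\sigma}$ has trace zero,
and both of its off-diagonal entries are nonzero.\\
(iii) If $MW_0$ is not a multiple of $W_0$, then $t_{\sigma}\neq0$ for all $\sigma\in\Sigma$.
\end{prp}

{\it Proof:} The solutions of $\dbar W=V_1W$ are the holomorphic sections of
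the normal bundle of $\C\times0$ in the flopped tube.
Over $\Delta$, this bundle has the frame
$$\partial_{p^+}=x^{-1}\partial_p, \qquad \partial_{s^+}=x\,\partial_s.$$
Let $e+ze'+O(z^2)$ be the image of $\partial_p$ in $N$ near $y$
and put $\gamma=\det(e,e')$.
The differential of $\Psi$ thus identifies the solutions with the holomorphic functions
$\C-\Sigma\lra\C^2$ whose expansion at each $\sigma\in\Sigma$ has the form
\begin{equation}\label{pole_e}
\frac{t_{\sigma}e_{\sigma}}{z-\sigma}+w_{\sigma}+O(z-\sigma),
\qquad\hbox{with}\quad \det(e_{\sigma},w_{\sigma})=\gamma t_{\sigma}.
\end{equation}
The number $t_{\sigma}$ is a nonzero multiple of the $\partial_{p^+}$-component
of the section at~$\sigma$.
A function of this kind that tends to $W_0$ is given by~\eqref{rat_e},
and \eqref{pole_e} becomes a linear system for the numbers~$t_{\sigma}$.

If $\gamma\neq0$, we take $\Sigma=\{0\}$.
The unique solution is $t_0=\det(e,W_0)/\gamma$, and so
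$$M=\frac{1}{\gamma}\begin{pmatrix}-e^ue^v&(e^u)^2\\-(e^v)^2&e^ue^v\end{pmatrix}.$$
All three claims follow in this case.

If $\gamma=0$, we take $\Sigma=\{0,\sigma\}$ with $\chi(\sigma)^2\neq1$.
This is possible because $A^2\not\cong\O_E$.
The number $\gamma'=\det(e,e_{\sigma})/\sigma$ is then nonzero, and
the unique solution is
$$t_0=\det(e_{\sigma},W_0)/\gamma', \qquad t_{\sigma}=\det(e,W_0)/\gamma'.$$
The trace of $M$ is again zero.
Its off-diagonal entries are $2\chi(\sigma)(e^u)^2/\gamma'$ and
$-2\chi(\sigma)^{-1}(e^v)^2/\gamma'$.
If $t_{\sigma}=0$, both $W_0$ and $MW_0$ are multiples of~$e$.
If $t_0=0$, both are multiples of~$e_{\sigma}$.
This gives~(iii).

We fix $\Sigma$ as in Proposition~\ref{scat_prp} and reserve the notation $V_1$
for the corresponding compactly supported function.
By~(ii), the matrix $HM$ has equal diagonal entries and nonzero off-diagonal entries.
Its eigenvalues are therefore distinct, and both components of each eigenvector are nonzero.
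We also fix a nonzero eigenvalue $\nu$ of~$HM$.

\section{Holomorphic Curves over Large Covers}
\label{anal_sec}

In Subsection~\ref{setup_subs}, we state an existence result for~\eqref{CR_e} over
a sequence of covers of~$E$.
It is proved in Subsection~\ref{exist_subs} and applied in Subsection~\ref{mainpf_subs}.

\subsection{Setup}
\label{setup_subs}

The covers are provided by the next lemma, which is proved in Appendix~\ref{lattice_app}.

\begin{lmm}
\label{lattice_lmm}
Let $\cU$ be a nonempty open subset of the upper half-plane.
There are sublattices $\Lambda_n=\omega_n(\Z+\tau_n\Z)$ of $\Lambda$ and
numbers $\ve_n\in\C$ such that
$$|\omega_n|\lra\infty, \qquad \tau_n\lra\tau\in\cU, \qquad
\chi(\lambda)=\exp\big(\ve_n\bar\lambda-\bar\ve_n\lambda\big)
~~\forall\,\lambda\in\Lambda_n,$$
and the numbers $\beta_n=\fa_n\ve_n/\pi$ converge,
where $\fa_n$ is the area of $\C/\Lambda_n$.
\end{lmm}

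Let $\beta=\lim\beta_n$.
Replacing $\Lambda_n$ by $2\Lambda_n$ multiplies $\beta$ by~$4$.
Since $\nu\neq0$, we can thus assume that $\beta\neq\nu$.
There is then a vector $W_*\in\C^2$ such that
\begin{equation}\label{Wstar_e}
HMW_*=\nu W_* \qquad\hbox{and}\qquad \kappa\big(W_*^uW_*^v\big)^k=\beta-\nu.
\end{equation}
Let $\cW$ be the solution of Proposition~\ref{scat_prp} with limit~$W_*$.
Since $MW_*=\nu HW_*$ is not a multiple of~$W_*$,
all numbers $t_{\sigma}(W_*)$ are nonzero.

We denote by $Y_n$ the quotient by $\Lambda_n$ of the tube flopped at $\Sigma+\Lambda_n$.
Let $\Pi_n\subset\C$ be the parallelogram centered at $0$ with sides
$\omega_n$ and $\omega_n\tau_n$.
We consider only large $n$, so that $\Sigma+\Delta\subset\frac12\Pi_n$.
Put
$$r_n=(\pi/\fa_n)^{1/2k} \qquad\hbox{and}\qquad
S_n(z)=\exp\big((\ve_n\bar z-\bar\ve_nz)H\big).$$
The matrix $S_n(z)$ is unitary and diagonal, with determinant~$1$.
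The graph of a function $r_nS_nW$ descends to $Y_n$ if and only if
$W$ is $\Lambda_n$-periodic.

\begin{prp}
\label{exist_prp}
For all large $n$, there is a smooth $\Lambda_n$-periodic function $W_n$
such that the graph of $r_nS_nW_n$ is a holomorphic curve $E_n\subset Y_n$
whose normal bundle has no nonzero holomorphic sections.
Furthermore,
\begin{equation}\label{conv_e}
\sup_{\Pi_n}|W_n-\cW|\lra0.
\end{equation}
\end{prp}

\subsection{Proof of Proposition~\ref{exist_prp}}
\label{exist_subs}

The substitution $w=r_nS_nW$ turns~\eqref{CR_e} into $\dbar W=\cN_n(W)$, where
\begin{equation}\label{N_e}
\cN_n(W)=r_n^{-1}S_n^{-1}V(z,r_nS_nW)-\ve_nHW
-\mu(z,r_nS_nW)\big(\partial W-\bar\ve_nHW\big).
\end{equation}
The main terms in~\eqref{N_e} will be $V_1W$ and
$$b_n(W)=\frac{\pi}{\fa_n}\big(\kappa(W^uW^v)^k-\beta_n\big)HW.$$

We identify functions on $\C/\Lambda_n$ with functions on $\C$ supported in $\Pi_n$
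and use the norm
$$\|g\|=\|g\|_{L^1}+\|g\|_{L^4}.$$
Let $T$ be the convolution with $1/\pi z$ on~$\C$.
Let $T_ng$ be the function on $\C/\Lambda_n$ of mean zero such that
$$\dbar T_ng=g-\frac{1}{\fa_n}\int_{\Pi_n}\!g.$$
Put $\ell_n=|\omega_n|$, so that $\fa_n$ is comparable to~$\ell_n^2$.
All constants below are independent of~$n$.

\begin{lmm}
\label{est_lmm}
For every function $g$ on $\C/\Lambda_n$,
\begin{equation}\label{est_e1}
\|T_ng\|_{L^{\infty}}\le C\|g\|, \qquad \|T_ng\|\le C\ell_n\|g\|, \qquad
\|\partial T_ng\|\le Cr_n^{-1/2}\|g\|.
\end{equation}
If either $z\in\Sigma+\Delta$, or $z\in\Pi_n$ and $g$ is supported in $\Sigma+\Delta$, then
\begin{equation}\label{est_e2}
\big|T_ng(z)-Tg(z)\big|\le C\ell_n^{-1}\|g\|.
\end{equation}
\end{lmm}

{\it Proof:} The operator $T_n$ is the convolution with
$K_n(z)=\omega_n^{-1}K_{\tau_n}(z/\omega_n)$, where $\pi K_{\tau}$ is
the Weierstrass $\zeta$-function of $\Z+\tau\Z$, made periodic by subtracting
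an $\R$-linear function.
Since the numbers $\tau_n$ lie in a compact subset of the upper half-plane,
$$\big|K_n(z)-1/\pi z\big|\le C\ell_n^{-1} \qquad\forall~z\in\tfrac32\Pi_n.$$
This gives~\eqref{est_e2}.
It also shows that $|K_n|\le C/|z|$ on~$\Pi_n$.
Thus, $K_n$ is the sum of a function bounded in $L^{4/3}$ and
a function bounded in~$L^{\infty}$, and $\|K_n\|_{L^1}\le C\ell_n$.
The first two bounds in~\eqref{est_e1} follow from the inequalities of H\"older and Young.

By the Calder\'on-Zygmund inequality and scale invariance,
the operators $\partial T_n$ are bounded on $L^q$, uniformly in~$n$,
for each $1<q<\infty$.
We apply this with $q=4$ and with $q=4k/(4k-1)$.
In the second case, it gives
$$\|\partial T_ng\|_{L^1}\le \fa_n^{1/4k}\|\partial T_ng\|_{L^q}
\le Cr_n^{-1/2}\|g\|_{L^q}\le Cr_n^{-1/2}\|g\|.$$
This completes the proof of the lemma.

We look for a solution of $\dbar W=\cN_n(W)$ in the form $W=W_0+T_ng$,
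with $W_0\in\C^2$, by solving the system
\begin{gather}
\label{sys_e1} g=\cN_n(W_0+T_ng)-b_n(W_0),\\
\label{sys_e2} \int_{\Pi_n}\!g+\fa_nb_n(W_0)=0.
\end{gather}
Define $\cR_n(W_0,g)$ by writing the right-hand side of~\eqref{sys_e1} as
$$V_1(W_0+Tg)+\cR_n(W_0,g).$$
On any bounded set of pairs $(W_0,g)$, the function $W$ is uniformly bounded
by~\eqref{est_e1}.
Thus, $\cR_n$ is defined there for large~$n$.
It is holomorphic, because $\mu$ and $V$ are holomorphic in~$w$.

{\it Claim:} On bounded sets, $\|\cR_n(W_0,g)\|\le C\big(r_n^{1/2}+\ell_n^{-1}\big)$.

{\it Proof of the Claim:} The matrix $S_n$ commutes with $H$ and preserves~$uv$.
By~\eqref{normal_e} and~\eqref{N_e}, $\cR_n$ is therefore the sum of the following terms.
\begin{itemize}
\item The difference $b_n(W)-b_n(W_0)$ is bounded pointwise by $C|T_ng|/\fa_n$.
Its norm is $O(\ell_n^{-1})$ by~\eqref{est_e1}.
\item The remainder in~\eqref{normal_e} gives a term bounded pointwise by
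$Cr_n^{2k+1}$, which is a multiple of $r_n/\fa_n$. Its norm is $O(r_n)$.
\item The modification of the nonlinear part of $V$ gives a term of size $O(r_n)$
supported in $\Sigma+\Delta$.
\item The linear part of $V$ leaves the error
$(S_n^{-1}V_1S_n-V_1)W+V_1(T_ng-Tg)$.
Its norm is $O(\ell_n^{-1})$ by~\eqref{est_e2}, since $\ve_n=O(\fa_n^{-1})$.
\item The last term in~\eqref{N_e} is bounded pointwise by
$Cr_n\big(|\partial T_ng|+\fa_n^{-1}\big)$.
Its norm is $O(r_n^{1/2})$ by~\eqref{est_e1}.
\end{itemize}
This proves the claim.

The operator $V_1T$ maps $L^1\cap L^4(\C)$ boundedly to the functions in $W^{1,4}$
supported in $\Sigma+\Delta$, and so is compact.
If $g=V_1Tg$, then $Tg$ solves $\dbar W=V_1W$ and tends to zero at infinity.
By Proposition~\ref{scat_prp}, $g=0$.
Thus, $1-V_1T$ is invertible.
Its inverse preserves the functions supported in~$\Pi_n$,
and \eqref{sys_e1} is equivalent to
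\begin{equation}\label{fix_e}
g=g_{\infty}(W_0)+(1-V_1T)^{-1}\cR_n(W_0,g),
\qquad\hbox{where}\quad g_{\infty}(W_0)=(1-V_1T)^{-1}V_1W_0.
\end{equation}
The function $W_0+Tg_{\infty}(W_0)$ is the solution described in Proposition~\ref{scat_prp}.
Comparing the coefficients of $1/z$ at infinity, we obtain
\begin{equation}\label{res_e}
\int_{\C}g_{\infty}(W_0)=\pi MW_0.
\end{equation}

By the claim and the Cauchy estimates, $\cR_n$ and its derivative tend to zero
on bounded sets.
For large $n$ and $|W_0-W_*|<1$, the right-hand side of~\eqref{fix_e} is thus a contraction
of the unit ball around $g_{\infty}(W_0)$.
Its fixed point $g_n(W_0)$ is holomorphic in $W_0$ and
converges to $g_{\infty}(W_0)$ in norm, uniformly in~$W_0$.
Equation~\eqref{sys_e2} becomes $G_n(W_0)=0$, where
$$G_n(W_0)=\frac{1}{\pi}H\bigg(\int_{\Pi_n}\!g_n(W_0)+\fa_nb_n(W_0)\bigg).$$
By~\eqref{res_e}, the holomorphic maps $G_n$ converge uniformly to
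$$G(W_0)=HMW_0+\big(\kappa(W_0^uW_0^v)^k-\beta\big)W_0.$$

By~\eqref{Wstar_e}, $G(W_*)=0$.
The differential of $G$ at $W_*$ multiplies $W_*$ by $2k(\beta-\nu)$.
On the quotient $\C^2/\C W_*$, it acts by $\nu'-\nu$,
where $\nu'$ is the other eigenvalue of~$HM$.
Thus, $W_*$ is a nondegenerate zero of~$G$, and
the maps $G_n$ have nondegenerate zeros $W_{0,n}$ converging to~$W_*$.
The function
$$W_n=W_{0,n}+T_ng_n(W_{0,n})$$
solves $\dbar W=\cN_n(W)$.
It lies in $W^{1,4}\subset C^{1/2}$ and so is smooth by elliptic regularity.
The convergence~\eqref{conv_e} follows from the first bound in~\eqref{est_e1}
and from~\eqref{est_e2}.

Finally, suppose $\xi$ is a periodic solution of the linearized equation at~$W_n$.
Let $\xi_0$ be its mean and $\eta=\dbar\xi-db_n(\xi_0)$,
with the differential taken at~$W_{0,n}$.
Then $\xi=\xi_0+T_n\eta$, and $(\xi_0,\eta)$ solves the linearization
of \eqref{sys_e1} and~\eqref{sys_e2}.
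The first equation gives $\eta=dg_n(\xi_0)$, and
the second then gives $dG_n(\xi_0)=0$.
Thus, $\xi_0=0$, $\eta=0$, and $\xi=0$.

\subsection{Proof of Theorem~\ref{main_thm}}
\label{mainpf_subs}

We apply Proposition~\ref{exist_prp} with $\cU=j^{-1}(U)$.
The curve $E_n$ is the torus $\C/\Lambda_n$ with the complex structure defined by
$\dbar+\mu\partial$, and $\sup|\mu|=O(r_n)$.
The identity map from $\C/\Lambda_n$ to $E_n$ is thus quasiconformal
with dilatation tending to~$1$.
It follows that $j(E_n)$ converges to $j(\tau)$ and so lies in $U$ for large~$n$.

{\it The map $\Psi$ is defined along $E_n$.}
After a translation by $\sigma\in\Sigma$, the part of $E_n$ over $\sigma+\Delta$
is given in the coordinates~\eqref{flop_e} by
$$\phi(z)+r_n\zeta(z)+o(r_n), \qquad z\in\Delta,$$
where the vector field $\zeta$ represents the normal section~$\cW$.
Suppose it meets $R^+$ at $z=z_n$.
The vanishing of $x$ and~\eqref{phi_e} give $z_n=O(r_n)$.
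The $p^+$-coordinate of this point is then $r_n\,dp^+(\zeta(0))+o(r_n)$,
again by~\eqref{phi_e}.
Since $dp^+(\zeta(0))$ is a nonzero multiple of $t_{\sigma}(W_*)$,
this is impossible for large~$n$.
Thus, $\Psi$ is locally biholomorphic near $E_n$ and restricts to an immersion
$$f_n\!:E_n\lra X$$
whose normal bundle has no nonzero sections.
Let $C_n=f_n(E_n)$.

The parts of $E_n$ over $\Sigma+\Delta$ are mapped into arbitrarily small neighborhoods
of $R\cup\Phi(\Delta\times0)$ as $n$ grows.
Let $\Omega\subset\C$ be the nonempty open set of points whose image in $E$
lies outside of this compact set.
Fix $z_0\in\Omega$.
For large~$n$, the points of $E_n$ mapped to a small neighborhood of $\Phi(z_0,0)$
in the fiber $\Phi(z_0\times B)$ are those over $z_0+\lambda\in\Pi_n$,
with $\lambda\in\Lambda$.
By~\eqref{conv_e}, the $w$-coordinates of their images are
\begin{equation}\label{fiber_e}
r_nD_{\lambda}^{-1}S_n(z_0+\lambda)\big(\cW(z_0+\lambda)+o(1)\big),
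\end{equation}
with the error term uniform in~$\lambda$.

{\it The map $f_n$ is birational onto $C_n$.}
On $\Omega$, the function $\cW^u$ agrees with a rational function
which has poles exactly at the points of $\Sigma$ and tends to $W_*^u$ at infinity.
Its absolute value is neither constant nor invariant under a nonzero translation.
We can therefore choose $z_0\in\Omega$, outside of countably many real-analytic curves,
so that
$$\big|\cW^u(z_0)\big|\neq\big|W_*^u\big| \qquad\hbox{and}\qquad
\big|\cW^u(z_0)\big|\neq\big|\cW^u(z_0+\lambda)\big| \quad\forall\,\lambda\in\Lambda-0.$$
The numbers $|\cW^u(z_0+\lambda)|$ with $\lambda\neq0$ are then bounded away
from $|\cW^u(z_0)|$.
Since the matrices in~\eqref{fiber_e} are unitary and diagonal,
the image of the point of $E_n$ over $z_0$ has no other preimage for large~$n$.
As $f_n$ is an immersion, its degree onto $C_n$ is~$1$.
Thus, $C_n$ is a rigid elliptic curve with $j(C_n)\in U$.

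{\it No surface contains $C_n$ for infinitely many $n$.}
Suppose such a surface exists.
Choose $z_0\in\Omega$ so that it does not contain $\Phi(z_0\times B)$.
Let $P(w)\neq0$ be the leading homogeneous part at $w=0$ of the restriction
of its local equation to this fiber.
Taking the limit in~\eqref{fiber_e} with $\lambda$ fixed, we obtain
\begin{equation}\label{vanish_e}
P\big(D_{\lambda}^{-1}\cW(z_0+\lambda)\big)=0 \qquad\forall\,\lambda\in\Lambda.
\end{equation}
On the other hand, by~\eqref{rat_e} and~\eqref{Wstar_e},
$$\frac{\cW^u(z)}{\cW^v(z)}=\frac{W_*^u}{W_*^v}
\bigg(1+\frac{2\nu}{z}+O\big(|z|^{-2}\big)\bigg).$$
Choose $\lambda_0\in\Lambda-0$ so that $\nu/\lambda_0$ is not purely imaginary.
The absolute value of the above ratio then takes infinitely many values
on $z_0+\Z\lambda_0$.
By~\eqref{vanish_e}, $P$ vanishes on infinitely many lines through the origin of~$\C^2$,
which is impossible.
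This completes the proof of Theorem~\ref{main_thm}.

\section{Plane Cubics on a Quintic Threefold}
\label{alg_sec}

In this section, we show that a plane cubic on a general quintic and
the residual conic in its plane satisfy the assumptions of Theorem~\ref{main_thm}.
Lemma~\ref{first_lmm} describes the normal bundle of the cubic.
Lemma~\ref{high_lmm} shows that linearity to order~$5$ imposes two conditions,
while the connection provides only one parameter.

\subsection{The Normal Bundle}

Let $E\subset\P^4$ be a smooth plane cubic.
We choose coordinates $x_0,x_1,x_2,y_1,y_2$ so that
$$E=\{f(x)=y_1=y_2=0\}.$$
A quintic containing $E$ is defined by a polynomial
\begin{equation}\label{F_e}
F=fq+y_1h_1+y_2h_2+F', \qquad F'\in(y_1,y_2)^2,
\end{equation}
where $q$ is a quadratic form in $x$ and $h_1,h_2$ are quartic forms in~$x$.
If $q,h_1,h_2$ have no common zero on~$E$, the quintic is smooth along $E$ and
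the normal bundle $N$ of $E$ in the quintic is determined by the exact sequence
\begin{equation}\label{ses_e}
0\lra N\lra\O_E(3)\oplus\O_E(1)^{\oplus2}
\xrightarrow{(q,h_1,h_2)}\O_E(5)\lra0.
\end{equation}
If $N=A\oplus A^{-1}$ with $\deg A=0$ and $A^2\not\cong\O_E$,
tensoring~\eqref{ses_e} with $A^{-1}$ gives a connecting homomorphism
$$\delta\!:H^0\big(A^{-1}(5)\big)\lra H^1\big(N\otimes A^{-1}\big)=H^1(\O_E).$$
The coordinates $y_i$ then induce linear forms on~$N$,
$$y_i=a_iu+c_iv, \qquad\hbox{with}\quad
a_i\in H^0\big(A^{-1}(1)\big),~~c_i\in H^0\big(A(1)\big).$$

\begin{lmm}
\label{first_lmm}
For a general triple $(q,h_1,h_2)$, the following statements hold.\\
(i) The conic $q=0$ is smooth and meets $E$ in a set $\Gamma$ of six distinct points.\\
(ii) The quintic is smooth along $E$, and $N=A\oplus A^{-1}$ with $\deg A=0$ and
$A^i\not\cong\O_E$ for $1\le i\le6$.\\
(iii) For one of the two choices of $A$, the sections $a_1$ and $c_1$
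do not vanish on $\Gamma$ and $\delta(a_1^3c_1^2)\neq0$.
\end{lmm}

{\it Proof:} A general conic is smooth.
Since $\det N\cong\O_E$, the remaining conditions are open,
and it is enough to find one triple satisfying them.
Let $A$ be a line bundle of degree~$0$ which is not torsion.
Choose sections $a_1,a_2$ of $A^{-1}(1)$ and $c_1,c_2$ of $A(1)$ with
pairwise disjoint zero sets.
After rescaling $a_1$, the section
$$q=a_1c_2-a_2c_1\in H^0\big(\O_E(2)\big)$$
has six simple zeros by Bertini's theorem.
None of the four sections vanishes at any of them.

Let $\rho$ be a nowhere-zero section of $A(3)|_{\Gamma}$.
Since $H^1(\O_E(4)(-\Gamma))=0$, there are quartic forms such that
$$(h_1,h_2)|_{\Gamma}=\rho\cdot(a_2,-a_1).$$
By~\eqref{ses_e}, $N$ projects isomorphically onto the sheaf of sections
of $\O_E(1)^{\oplus2}$ that are proportional to $(a_1,a_2)$ along~$\Gamma$.
This sheaf is also the image of the injection
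$$A\oplus A^{-1}\lra\O_E(1)^{\oplus2}, \qquad
(u,v)\lra(a_1u+c_1v,\,a_2u+c_2v).$$
This gives (ii) and the first part of~(iii).

The kernel of $\delta$ consists of the sections $q\xi_0+h_1\xi_1+h_2\xi_2$,
with $\xi_0\in H^0(A^{-1}(3))$ and $\xi_1,\xi_2\in H^0(A^{-1}(1))$.
Their restrictions to $\Gamma$ lie in $\rho K$, where
$$K=\big\{(a_2\xi_1-a_1\xi_2)|_{\Gamma}\!:\,\xi_1,\xi_2\in H^0\big(A^{-1}(1)\big)\big\}.$$
The pairs $(\xi_1,\xi_2)$ form a six-dimensional space,
and the pair $(a_1,a_2)$ gives zero.
Thus, $K$ is a proper subspace of $H^0(A^{-2}(2)|_{\Gamma})\cong\C^6$.
Since $K$ is independent of $\rho$ and $a_1^3c_1^2$ does not vanish on~$\Gamma$,
we can choose $\rho$ so that $a_1^3c_1^2/\rho\notin K$.
Then, $\delta(a_1^3c_1^2)\neq0$.

\subsection{The Higher-Order Terms}

We fix a triple $(q,h_1,h_2)$ as in Lemma~\ref{first_lmm} and
a quadratic form $Q(x)$ that restricts to $a_1c_1$ on~$E$.

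\begin{lmm}
\label{high_lmm}
Let $F$ be as in~\eqref{F_e} and $\nabla$ a holomorphic connection on~$A$.
There is at most one pair $(\alpha_3,\alpha_5)\in\C^2$ such that
$(E,\nabla)$ is linear to order $5$ in the quintic defined by
$$F+\alpha_3Qy_1^3+\alpha_5y_1^5.$$
\end{lmm}

{\it Proof:} Let $\cJ$ be the ideal sheaf of $E$ in~$\P^4$.
We view $A_{\nabla}$ as a line bundle on a tubular neighborhood of $E$ in~$\P^4$.
Let $i$ be $3$ or $5$, and let $G$ be a quintic form lying in~$\cJ^i$.
It induces a polynomial of degree $i$ on~$N$.
We denote the coefficient of $u(uv)^{(i-1)/2}$ in this polynomial by
$$G_i\in H^0\big(A^{-1}(5)\big).$$
We first show that if $(E,\nabla)$ is linear to order $i$ for both $F$ and $F+G$, then
\begin{equation}\label{deltaG_e}
\delta(G_i)=0.
\end{equation}

Let $\hat u,\hat v$ be extensions of $u,v$ for $F$ and $\hat u'$ an extension of $u$ for $F+G$.
The ideals $(F)+\cJ^i$ and $(F+G)+\cJ^i$ coincide,
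and so we can compare $\hat u$ and $\hat u'$ modulo this ideal.
By (ii) of Lemma~\ref{first_lmm}, the only sections of
$A\otimes\textnormal{Sym}^mN^*$ with $2\le m\le4$ are the multiples of~$u^2v$.
After adding a multiple of $\hat u^2\hat v$ to $\hat u$,
we can thus assume that $\hat u$ and $\hat u'$ agree modulo $(F)+\cJ^i$.

We can then lift $\hat u$ and $\hat u'$ to local sections $s_l$ and $s_l'$
of $A_{\nabla}$ on open subsets of $\P^4$ so that $d_l=s_l'-s_l$ lies in~$\cJ^i$.
On the overlaps,
$$s_l-s_m\equiv\theta_{lm}F \qquad\hbox{and}\qquad
s_l'-s_m'\equiv\theta_{lm}'(F+G) \qquad \bmod~\cJ^{i+1}$$
for some sections $\theta_{lm}$ and $\theta_{lm}'$ of $A_{\nabla}(-5)$.
It follows that
$$d_l-d_m\equiv\theta_{lm}'G \qquad \bmod~(F)+\cJ^{i+1}.$$
Thus, the cocycle $\theta_{lm}'|_E\cdot G$ with values in
$A\otimes\textnormal{Sym}^iN^*$ is a coboundary.
The class of $\theta_{lm}'|_E$ in $H^1(A(-5))$ is the obstruction to lifting $u$
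to $A\otimes\cJ/\cJ^2$.
Up to sign, this is the $A$-component of the extension class of~\eqref{ses_e},
and the cup product with it is~$\delta$.
Projecting to the trivial summand of $A\otimes\textnormal{Sym}^iN^*$,
we obtain~\eqref{deltaG_e}.

Suppose now that two pairs have the property in the lemma.
After changing $F'$, we can assume that they are $(0,0)$ and $(\alpha_3,\alpha_5)$.
Let $G=\alpha_3Qy_1^3+\alpha_5y_1^5$.
Then $G_3=3\alpha_3a_1^3c_1^2$, and so $\alpha_3=0$ by~\eqref{deltaG_e} and
(iii) of Lemma~\ref{first_lmm}.
Thus, $G$ lies in $\cJ^5$ and $G_5=10\alpha_5a_1^3c_1^2$.
For the same reason, $\alpha_5=0$.

\subsection{Proof of Theorem~\ref{quintic_thm}}

Let $\fP$ be the variety of pairs $(F,E)$, where $E\subset\P^4$ is a smooth plane cubic
and $F$ is a quintic form vanishing on~$E$.
It is a vector bundle of rank $126-15$ over an irreducible variety of dimension~$15$.
Thus, $\fP$ is irreducible and has the same dimension as the space of all quintic forms.

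Let $\fP'\subset\fP$ be the set of pairs satisfying (ii) of Lemma~\ref{first_lmm}
such that $(E,\nabla)$ is linear to order $5$ for some~$\nabla$.
The restriction of $A_{\nabla}$ to an infinitesimal neighborhood of $E$
has an algebraic description.
It is obtained by pulling back $A$ by local retractions onto $E$ and
gluing the pullbacks by the Taylor expansion of the parallel transport.
Since this construction works in families, the tuples
$(F,E,A,\nabla,\hat u,\hat v)$ are parametrized by a scheme of finite type.
By Chevalley's theorem, $\fP'$ is constructible.

We claim that $\fP'$ is not dense in~$\fP$.
Otherwise, it would contain a nonempty open subset.
For some $E$ and some $(q,h_1,h_2)$ as in Lemma~\ref{first_lmm},
it would then contain a nonempty open subset of the affine space $\mathbb A$
of the corresponding forms~\eqref{F_e}.
The connections on $A$ form an affine line~$\mathbb L$.
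Let $\mathcal B\subset\mathbb A\times\mathbb L$ be the constructible set of
pairs $(F,\nabla)$ for which $(E,\nabla)$ is linear to order~$5$.
By Lemma~\ref{high_lmm}, the map
$$\mathcal B\times\C^2\lra\mathbb A\times\mathbb L, \qquad
(F,\nabla,\alpha_3,\alpha_5)\lra\big(F+\alpha_3Qy_1^3+\alpha_5y_1^5,\nabla\big),$$
is injective.
Thus, $\dim\mathcal B<\dim\mathbb A$, and the projection of $\mathcal B$
is not dense in~$\mathbb A$.
This proves the claim.

Let $(F,E)$ be a general element of~$\fP$.
The quintic $X=\{F=0\}$ is smooth along $E$ by Lemma~\ref{first_lmm}
and outside of $E$ by Bertini's theorem.
By the claim, $E$ is twisted, with $k_0=2$.
Since $H^0(N)=0$, the curve $E$ is isolated in~$X$.
The projection from $\fP$ to the space of quintic forms is therefore
generically finite and so dominant.

The smooth conic $R=\{q=y_1=y_2=0\}$ lies in~$X$.
By~\cite{Ka}, every smooth conic on a general quintic has normal bundle $\O(-1)^{\oplus2}$.
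Let $y\in\Gamma$.
Since $R$ meets $E$ transversally, $T_yR$ maps onto a line $\C e\subset N_y$.
Since $y_1$ vanishes on~$R$,
$$a_1(y)e^u+c_1(y)e^v=0.$$
By (iii) of Lemma~\ref{first_lmm}, this implies that $e^u$ and $e^v$ are both nonzero.

Thus, Theorem~\ref{main_thm} applies to every pair in a nonempty Zariski open subset of~$\fP$.
The image of this subset contains a nonempty Zariski open set of quintics,
and Theorem~\ref{quintic_thm} follows.

\appendix

\section{Some Geometry of Numbers}
\label{lattice_app}

In this appendix, we prove Lemma~\ref{lattice_lmm}.
The argument uses a standard property of best simultaneous approximations (cf.~\cite{Ch}),
whose proof is included.

\begin{lmm}
\label{approx_lmm}
There is a constant $C$ with the following property.
For arbitrarily large $\ell$, there exist a sublattice $\Lambda'\subset\Lambda$ and
$\ve\in\C$ such that every point of $\C$ is within distance $\ell$ of~$\Lambda'$,
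$$|\ve|\le C\ell^{-2}, \qquad\hbox{and}\qquad
\chi(\lambda)=\exp\big(\ve\bar\lambda-\bar\ve\lambda\big)
\quad\forall\,\lambda\in\Lambda'.$$
\end{lmm}

{\it Proof:} If $\chi$ has finite order, we take $\Lambda'=\ker\chi$ and $\ve=0$.
Otherwise, we identify $\Lambda$ with~$\Z^2$, which changes distances by a bounded factor,
and write
$$\chi(\lambda)=\exp\big(2\pi\mathfrak i\langle\theta,\lambda\rangle\big),
\qquad \theta\in\R^2-\Q^2.$$
Let $d_m$ be the distance from $m\theta$ to~$\Z^2$.
These numbers are positive, and their infimum is zero by Dirichlet's theorem.
Thus, there are infinitely many $q$ such that $d_q<d_m$ whenever $0<m<q$.
For each such $q$, choose $p\in\Z^2$ with $|q\theta-p|=d_q$.
Let
$$L=\Z^2+\Z\,p/q,$$
and let $\varrho$ be the length of a shortest nonzero vector in~$L$.

Since $L\subset q^{-1}\Z^2$, $\varrho\ge1/q$.
Every element of $L-\Z^2$ is congruent modulo $\Z^2$ to $\pm mp/q$ with $0<m\le q/2$.
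Its length is therefore at least
$$d_m-md_q/q\ge d_q/2.$$
The same bound holds for the nonzero elements of~$\Z^2$.
Thus, $\varrho\ge d_q/2$ and
\begin{equation}\label{approx_e}
|\theta-p/q|=d_q/q\le2\varrho^2.
\end{equation}
Since $p/q$ converges to $\theta\notin\Q^2$, the covolume of $L$ tends to zero,
and so does~$\varrho$.

Let $\Lambda'\subset\Z^2$ be the lattice dual to~$L$.
It is obtained from $L$ by rotating through a right angle and dividing by the covolume.
The product of the lengths of the vectors in a reduced basis of $L$
is at most twice the covolume.
Thus, $\Lambda'$ has a basis of vectors of length at most $2/\varrho$,
and we can take $\ell$ to be a fixed multiple of~$1/\varrho$.
For $\lambda\in\Lambda'$,
$$\chi(\lambda)=\exp\big(2\pi\mathfrak i\langle\theta-p/q,\lambda\rangle\big).$$
The exponent equals $\ve\bar\lambda-\bar\ve\lambda$ for a unique $\ve\in\C$,
and $|\ve|\le C\ell^{-2}$ by~\eqref{approx_e}.

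{\it Proof of Lemma~\ref{lattice_lmm}:}
Fix $\tau_0\in\cU$ and a large constant~$K$.
For $\ell$, $\Lambda'$, and $\ve$ as in Lemma~\ref{approx_lmm},
choose $\omega,\omega'\in\Lambda'$ within distance $\ell$ of $K\ell$ and $K\ell\tau_0$,
respectively.
If $K$ is large enough, the ratios $\omega'/\omega$ lie in a fixed compact subset of~$\cU$.
The covolume of $\Z\omega+\Z\omega'$ is at most a fixed multiple of~$\ell^2$,
and so its product with $\ve$ is bounded.
The lemma follows by letting $\ell$ tend to infinity and passing to a subsequence.

\begin{thebibliography}{BCOV}

\bibitem[Ar]{Ar} V.~Arnold,
{\it Bifurcations of invariant manifolds of differential equations and normal forms
in neighborhoods of elliptic curves}, Funct.~Anal.~Appl.~10 (1976), no.~4.

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri, and C.~Vafa,
{\it Holomorphic anomalies in topological field theories},
Nucl.~Phys.~B405 (1993), 279--304.

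\bibitem[BL]{BL} G.~Birkhoff and D.~Lewis,
{\it On the periodic motions near a given periodic motion of a dynamical system},
Ann.~Mat.~Pura Appl.~12 (1934), 117--133.

\bibitem[Ch]{Ch} N.~Chevallier,
{\it Best simultaneous Diophantine approximations and multidimensional continued
fraction expansions}, Mosc.~J.~Comb.~Number Theory 3 (2013), 3--56.

\bibitem[Cl]{Cl} H.~Clemens,
{\it Homological equivalence, modulo algebraic equivalence, is not finitely generated},
Publ.~Math.~IHES 58 (1983), 19--38.

\bibitem[FT]{FT} S.~Filip and V.~Tosatti,
{\it Nonlinearizable embeddings of elliptic curves in rational surfaces},
arXiv:2605.04160.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris, and J.~Starr,
{\it Families of rationally connected varieties}, J.~Amer.~Math.~Soc.~16 (2003), 57--67.

\bibitem[Ka]{Ka} S.~Katz,
{\it On the finiteness of rational curves on quintic threefolds},
Compositio Math.~60 (1986), 151--162.

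\bibitem[Kl]{Kl} H.~Kley,
{\it Rigid curves in complete intersection Calabi-Yau threefolds},
Compositio Math.~123 (2000), 185--208.

\bibitem[Kn]{Kn} A.~Knutsen,
{\it On isolated smooth curves of low genera in Calabi-Yau complete intersection threefolds},
arXiv:1009.4419.

\bibitem[Ko]{Ko} T.~Koike,
{\it Higher codimensional Ueda theory for a compact submanifold with unitary flat
normal bundle}, arXiv:1606.01837.

\bibitem[La]{La} S.~Lang,
{\it Hyperbolic and Diophantine analysis}, Bull.~Amer.~Math.~Soc.~14 (1986), 159--205.

\bibitem[Lau]{Lau} H.~Laufer,
{\it On $\C\P^1$ as an exceptional set},
in Recent Developments in Several Complex Variables,
Ann.~of Math.~Studies 100 (1981), 261--275.

\bibitem[Ra]{Ra} Z.~Ran,
{\it Regular and rigid curves on some Calabi-Yau and general-type complete intersections},
arXiv:2207.01096.

\bibitem[Re]{Re} M.~Reid,
{\it Minimal models of canonical 3-folds}, Adv.~Stud.~Pure Math.~1 (1983), 131--180.

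\bibitem[Ta]{Ta} C.~Taubes,
{\it Counting pseudo-holomorphic submanifolds in dimension 4},
J.~Diff.~Geom.~44 (1996), 818--893.

\bibitem[U]{U} T.~Ueda,
{\it On the neighborhood of a compact complex curve with topologically trivial
normal bundle}, J.~Math.~Kyoto Univ.~22 (1983), 583--607.

\bibitem[Va]{Va} I.~Vainsencher,
{\it Enumeration of $n$-fold tangent hyperplanes to a surface},
J.~Algebraic Geom.~4 (1995), 503--526.

\bibitem[Vo]{Vo} C.~Voisin,
{\it A geometric application of Nori's connectivity theorem},
Ann.~Scuola Norm.~Sup.~Pisa Cl.~Sci.~(5) 3 (2004), 637--656.

\bibitem[Z]{Z} A.~Zinger,
{\it The reduced genus 1 Gromov-Witten invariants of Calabi-Yau hypersurfaces},
J.~Amer.~Math.~Soc.~22 (2009), 691--737.

\end{thebibliography}

\end{document}
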